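\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Mas}{Mas}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\p}{\partial}

\begin{document}

\title{Manifold decompositions along closed sets and Courant's theorem for rough metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Morse--Maslov decomposition formula of Cox, Jones and Marzuola is extended from Lipschitz hypersurfaces to arbitrary closed sets. The Maslov index is evaluated without assuming unique continuation or invertibility of the Dirichlet problem, in terms of a Dirichlet-to-Neumann form and one correction term. For nodal decompositions we determine how large this term can be, and so find the optimal replacement for Courant's theorem in dimensions three and higher. For a continuous metric the $k$th eigenfunction, $k\ge2$, has at most $2(k-1)$ nodal domains. This is attained by metrics with any prescribed non-Osgood modulus of continuity, so Courant's theorem fails for H\"older metrics. For bounded measurable metrics the optimal bound is $k+r-1$, where $r$ is the multiplicity. In particular, a second eigenfunction can have arbitrarily many nodal domains.
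\end{abstract}

\maketitle

\section{Introduction}

Let $L=-\Delta_g+V$ be a Schr\"odinger operator on a compact manifold $M$. A natural way to count its negative eigenvalues is to cut $M$ along a set $\Sigma$, count on the pieces, and measure the effect of gluing them back. Cox, Jones and Marzuola \cite{CJM} did this when $\Sigma$ is a Lipschitz hypersurface separating $M$ into $\Omega_1$ and $\Omega_2$. Their main theorem reads
\begin{equation}\label{CJM}
\Mor(L^G)=\Mor(L^N_1)+\Mor(L^D_2)+\Mas(\beta(t);\mu(0)).
\end{equation}
Here $L^G$ acts on $M$, and $L_1^N$, $L_2^D$ act on the pieces, with Neumann and Dirichlet conditions on $\Sigma$. When the Dirichlet problems are invertible they expressed the Maslov index through Dirichlet-to-Neumann maps. Cutting along a regular nodal set then gave a formula for the nodal deficiency of a simple eigenvalue, and with it Courant's bound.

The nodal formula was extended to multiple eigenvalues in \cite{BCM}. In \cite{BCHS} it was refined so that the Dirichlet-to-Neumann map is taken at the eigenvalue itself, for planar domains or smoothly embedded nodal hypersurfaces. These arguments need regular pieces, and they need unique continuation. The latter is a real restriction. The metric in \cite{CJM} is only $L^\infty$, whereas in dimension $d\geq3$ unique continuation can fail even for H\"older coefficients \cite{P,Mi,Ma,Fi}.

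Theorem \ref{main} below removes these hypotheses. Its algebra is of a classical kind \cite{H}, and it has close relatives. Safarov \cite{S} extended Friedlander's comparison of Dirichlet and Neumann counting functions \cite{Fr} to irregular domains, and \cite{CMS} treats finite elements without unique continuation. For extensions with finite defect, \cite{BCLS} shows that the spectral shift can be computed without unique continuation. The formula we obtain contains a correction term $\kappa$. For a nodal decomposition unique continuation forces $\kappa=1$. Most of this paper is devoted to finding out how large $\kappa$ can be in general.

That question governs Courant's theorem for rough metrics. Alessandrini \cite{A98} proved that Courant's bound $k$ holds for $L^\infty$ coefficients when $d=2$, and that the weaker bound $2(k-1)$ holds for H\"older coefficients when $d\ge3$. In \cite[Problem 6.1]{A20} he asked under which conditions, short of unique continuation, the bound $k$ survives; see \cite{CH} for a recent generic result. For $L^\infty$ coefficients one has the elementary bound $k+r-1$, with $r$ the multiplicity, just as on graphs \cite{DGLS}. To our knowledge it was not known whether the bound $k$ ever fails for a uniformly elliptic operator. We show that both weaker bounds are sharp, already for the Laplace--Beltrami operator and on every manifold of dimension at least three. We also extend the bound $2(k-1)$ to all continuous metrics.

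\subsection*{Structure of the paper}
Section \ref{secResults} fixes notation and states the results, and Section \ref{secProof} proves the decomposition formula. In Section \ref{secKappa} we specialize to nodal sets and bound the correction term. Section \ref{secApp} constructs the metrics for which the resulting nodal bounds are attained.

\section{Definitions and results}\label{secResults}

Let $M$ be a compact connected manifold of dimension $d$, with Lipschitz (possibly empty) boundary. The metric $g$ is of class $L^\infty$: it is measurable, and $K^{-1}g_0\le g\le Kg_0$ for some smooth metric $g_0$. The potential $V$ is real and bounded. Each component of $\p M$ carries a Dirichlet or a Neumann condition, and $L^G$ is the resulting realization of $L$. The Morse index $\Mor$ of an operator or form is the maximal dimension of a negative definite subspace, and $\Mor_0=\Mor+\dim\ker$.

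Let $\Sigma\subset M$ be any closed set. Choose an open set $O\supset M\setminus\Sigma$ of full measure, and a closed subspace $\cH\subset H^1(O)$ that embeds compactly in $L^2(M)$. There are two basic choices.
\begin{enumerate}
\item[(A)] $O=M$, and $\cH$ is the form domain of $L^G$. This is available for every $\Sigma$.
\item[(B)] $\Sigma$ cuts $M$ into finitely many Lipschitz pieces $\Omega_i$, and $\cH$ is $\bigoplus H^1(\Omega_i)$ with the given Dirichlet conditions on $\p M$.
\end{enumerate}
On $\cH$ we consider the forms
\[
Q_\lambda(u,v)=\int_O\big[g(\nabla u,\nabla v)+(V-\lambda)uv\big],\qquad Q=Q_0 .
\]
Let $\cH_0$ be the closure of the set of $u\in\cH$ that vanish near $\Sigma$. The trace space is $X=\cH/\cH_0$, with quotient map $\gamma$. A closed subspace $Y\subset X$ is a boundary condition on $\Sigma$. We write $L^Y$ for the selfadjoint operator defined by $Q$ on $\gamma^{-1}Y$, and $L^D$ for the case $Y=\{0\}$.

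The weak solutions off $\Sigma$ form the space
\[
Z(\lambda)=\{u\in\cH: Q_\lambda(u,v)=0\text{ for all }v\in\cH_0\}.
\]
Each $u\in Z(\lambda)$ has a Neumann trace $\p u\in X^*$, given by $\p u(\gamma v)=Q_\lambda(u,v)$. We equip $X\oplus X^*$ with the symplectic form $\omega((x,\xi),(y,\zeta))=\zeta(x)-\xi(y)$ and set
\[
\mu(\lambda)=\{(\gamma u,\p u):u\in Z(\lambda)\},\qquad \beta_Y=Y\oplus Y^\circ,
\]
where $Y^\circ$ is the annihilator of $Y$. Finally, the \emph{Dirichlet-to-Neumann form} $\Lambda^Y$ on $Y\cap\gamma Z(0)$ and the \emph{correction term} $\kappa^Y$ are
\[
\Lambda^Y(\gamma u,\gamma v)=Q(u,v)\quad(u,v\in Z(0)),\qquad \kappa^Y=\dim(\ker L^D\cap\ker L^Y).
\]
The form is well defined because $Q(u,v)=\p u(\gamma v)=\p v(\gamma u)$.

We use the Maslov index for paths of Fredholm pairs \cite{Fu}. A negative crossing is counted at the initial point of a path but not at the final one. As in the proof of \cite[Theorem 1]{CJM}, $\Mas(\beta(t);\mu(0))$ is minus the index of the path of pairs $(\mu(0),\beta(t))$.

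\begin{theorem}\label{main}
Let $\Sigma$ be closed and let $g,V$ be of class $L^\infty$.
\begin{enumerate}
\item[(i)] For every closed subspace $Y\subset X$,
\begin{align*}
\Mor(L^Y)&=\Mor(L^D)+\Mor(\Lambda^Y)+\dim\ker L^D-\kappa^Y,\\
\dim\ker L^Y&=\dim\ker\Lambda^Y+\kappa^Y .
\end{align*}
\item[(ii)] Let $Y_t$, $0\le t\le1$, be a norm continuous path of closed subspaces, and put $\beta(t)=\beta_{Y_t}$. Then $\beta(t)$ and $\mu(0)$ are a Fredholm pair of Lagrangian subspaces, and
\[
\Mor(L^{Y_1})-\Mor(L^{Y_0})=\Mas(\beta(t);\mu(0))=\Mor(\Lambda^{Y_1})-\Mor(\Lambda^{Y_0})-\kappa^{Y_1}+\kappa^{Y_0}.
\]
\end{enumerate}
\end{theorem}

To recover \eqref{CJM}, use (B) with two pieces, so that $X=H^{1/2}(\Sigma)^2$, and take $Y_t=\{(x,tx)\}$. Then $L^{Y_0}=L_1^N\oplus L_2^D$ and $L^{Y_1}=L^G$. After changing the sign of the second Neumann trace, $\beta(t)$ is the path used in \cite{CJM}. If $L^D$ is invertible, the index becomes $\Mor(\Lambda_1+\Lambda_2)-\Mor(\Lambda_1)$, where $\Lambda_i$ is the Dirichlet-to-Neumann map of $\Omega_i$. This is \cite[Theorem 2]{CJM}, apart from the endpoint convention, which matters only if $L^G$ or $L^N_1$ has a kernel.

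Now let $\phi$ be an eigenfunction of $L^G$ whose eigenvalue has \emph{label} $k$ and multiplicity $r$, meaning that $\lambda_{k-1}<\lambda_k=\dots=\lambda_{k+r-1}<\lambda_{k+r}$. By the De Giorgi--Nash--Moser theory $\phi$ is continuous on $M$. Let $n(\phi)$ be its number of nodal domains. We use (A) with $\Sigma=\phi^{-1}(0)$, $Y=X$ and $L-\lambda_k$ in place of $L$, and drop the superscripts on $\Lambda$ and $\kappa$.

\begin{cor}\label{nodal}
For every eigenfunction $\phi$,
\[
k-n(\phi)=\Mor(\Lambda)+1-\kappa,\qquad r=\dim\ker\Lambda+\kappa,
\]
and hence $n(\phi)=k+r-1-\Mor_0(\Lambda)$. Here $\kappa$ is the dimension of the space of elements of $\ker(L^G-\lambda_k)$ that vanish on $\Sigma$ and are a multiple of $\phi$ on each nodal domain.
\end{cor}

Under unique continuation such an element is a multiple of $\phi$, so $\kappa=1$. This gives the formula of \cite[Theorem 1.1]{BCHS}, at the level of forms, in every dimension and for every nodal set. It applies when $g$ is log-Lipschitz. Indeed, Jeznach \cite[Theorem 1.1]{J} proved unique continuation for $\dv(A\nabla u)=0$ with $A$ log-Lipschitz, and the potential is removed locally by dividing by a positive $C^{1,\alpha}$ solution. For rougher metrics we have the following.

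\begin{theorem}\label{upper}
Let $d\ge3$ and $k\ge2$. Then $n(\phi)\le C(d,K)(k-1)$. If $g$ is continuous, then
\[
n(\phi)\le 2(k-1).
\]
\end{theorem}

The next two results show that the bounds $2(k-1)$ and $k+r-1$ cannot be improved. In both, $M$ is any compact connected manifold of dimension $d\ge3$ with smooth or empty boundary, the boundary conditions are as above, and $V=0$. A \emph{modulus} is a continuous, strictly increasing, concave function $\varpi$ on $[0,1]$ with $\varpi(0)=0$.

\begin{theorem}\label{holder}
Let $\varpi$ be a modulus with $\int_0^1ds/\varpi(s)<\infty$, and let $k\ge2$. There is a metric $g$ on $M$, with modulus of continuity $C\varpi$, such that $-\Delta_g$ has an eigenfunction with label $k$ and exactly $2(k-1)$ nodal domains.
\end{theorem}

Thus Courant's theorem fails, from $k=3$ on, for metrics that are $C^\alpha$ for every $\alpha<1$. For the class of metrics with modulus comparable to $s\log^p(1/s)$, it holds if and only if $p\le1$.

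\begin{theorem}\label{wada}
For every $k\ge2$ and $r\ge1$ there is an $L^\infty$ metric $g$ on $M$ such that $-\Delta_g$ has an eigenfunction with label $k$, multiplicity $r$ and exactly $k+r-1$ nodal domains.
\end{theorem}

For $L^\infty$ metrics there is therefore no bound in terms of $k$ alone, and the constant in Theorem \ref{upper} must depend on $K$. We do not determine its optimal growth in $K$.

\section{Proof of the main theorem}\label{secProof}

Since $\cH$ embeds compactly in $L^2$, the form $Q_\lambda$ defines a Fredholm operator of index zero from any closed subspace of $\cH$ to its dual.

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $N=\ker L^D$, and let $E$ be its $L^2$-orthogonal complement in $\cH_0$. The form $Q$ is invertible on $E$, with index $\Mor(L^D)$. Hence $\gamma^{-1}Y=E\oplus E'$, where $E'$ is the $Q$-orthogonal complement of $E$. Put
\[
Z_Y=Z(0)\cap\gamma^{-1}Y=\{u\in E':Q(u,N)=0\}.
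\]
The radical of $Q|_{Z_Y}$ contains $N$, and the form induced on $Z_Y/N$ is $\Lambda^Y$.

Write $N=(N\cap\ker L^Y)\oplus N_1$ and $\ell=\dim N_1=\dim N-\kappa^Y$. For nonzero $v\in N_1$ the functional $Q(v,\cdot)$ vanishes on $E$ but not on $\gamma^{-1}Y$. So there is an $\ell$-dimensional space $F\subset E'$ that $Q$ puts in duality with $N_1$. On $N_1\oplus F$ the form has matrix $\left(\begin{smallmatrix}0&I\\I&*\end{smallmatrix}\right)$, which is nondegenerate with index $\ell$.

Let $Z'$ be the $Q$-orthogonal complement of $N_1\oplus F$ in $E'$. Then $Z_Y=Z'\oplus N_1$. Therefore $Q|_{Z'}$ has index $\Mor(\Lambda^Y)$ and nullity $\dim\ker\Lambda^Y+\dim N-\ell$. Both formulas follow from the $Q$-orthogonal splitting $\gamma^{-1}Y=E\oplus(N_1\oplus F)\oplus Z'$.
\end{proof}

For part (ii) we follow the homotopy argument of \cite{CJM}, after discarding the solutions that $\Sigma$ cannot detect. Call $u\in\cH_0$ \emph{inner} if $Q_\lambda(u,\cdot)=0$ on all of $\cH$ for some $\lambda$.

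\begin{lemma}\label{inner}
In proving (ii) we may assume that $0$ is the only inner solution.
\end{lemma}

\begin{proof}
Let $\cI\subset\cH_0$ be the closed span of the inner solutions. Let $\cH'$ be its orthogonal complement for the inner product $Q_{-c}$, with $c$ large. Inner solutions are eigenfunctions of $L^X$, so $\cI$ and $\cH'$ are orthogonal for every $Q_\lambda$. Replacing $\cH$ by $\cH'$ leaves $X$ unchanged and lowers every $\Mor(L^Y)$ by the same number. If $u\in Z(\lambda)$, its component $u_\cI$ in $\cI$ satisfies $Q_\lambda(u_\cI,\cdot)=0$ on $\cH$. It has zero Cauchy data, so $\mu(\lambda)$ is unchanged too. The space $\cH'$ contains no nonzero inner solution, and the arguments below use only its Hilbert space structure.
\end{proof}

\begin{lemma}\label{lagr}
Under this assumption $\mu(\lambda)$ is a smooth path of Lagrangian subspaces. It forms a Fredholm pair with every $\beta_Y$, and $\mu(\lambda)\cap\beta_Y\cong\ker(L^Y-\lambda)$.
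\end{lemma}

\begin{proof}
The map $R_\lambda\colon\cH\to\cH_0^*$, $u\mapsto Q_\lambda(u,\cdot)$, has closed range, since its restriction to $\cH_0$ is Fredholm. Its adjoint is injective by assumption. So $R_\lambda$ is onto, and $Z(\lambda)=\ker R_\lambda$ depends smoothly on $\lambda$. The map $u\mapsto(\gamma u,Q_\lambda(u,\cdot))\in X\oplus\cH^*$ is injective with closed range. Hence $\mu(\lambda)$ is a smooth family of closed subspaces, isomorphic to $Z(\lambda)$.

The symmetry of $Q_\lambda$ makes $\mu(\lambda)$ isotropic. Suppose $(\gamma u,\xi)$ is $\omega$-orthogonal to $\mu(\lambda)$. Then $Q_\lambda(u,\cdot)-\xi\circ\gamma$ vanishes on $\ker R_\lambda$, so it equals $Q_\lambda(v,\cdot)$ for some $v\in\cH_0$. The function $u-v$ lies in $Z(\lambda)$ and has Cauchy data $(\gamma u,\xi)$. Thus $\mu(\lambda)$ is Lagrangian.

The description of $\mu(\lambda)\cap\beta_Y$ follows from the definitions. Given $(x,\xi)$, look for $u\in\cH$ with $\gamma u-x\in Y$ and $Q_\lambda(u,\cdot)=\xi\circ\gamma$ on $\gamma^{-1}Y$. By the Fredholm alternative it exists under finitely many continuous linear conditions on $(x,\xi)$. In that case $u\in Z(\lambda)$ and $(\gamma u,\p u)-(x,\xi)\in\beta_Y$. So $\mu(\lambda)+\beta_Y$ is closed and has finite codimension.
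\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $u(\lambda)\in Z(\lambda)$ be a smooth path, with Cauchy data $z(\lambda)$. Differentiating the definition of $\p u$ gives
\[
\omega(z,\dot z)=\big[Q_\lambda(\dot u,u)-\|u\|_{L^2}^2\big]-Q_\lambda(u,\dot u)=-\|u\|_{L^2}^2 .
\]
All crossings in $\lambda$ are therefore negative definite, and there are none for $\lambda\le\lambda_\infty:=-1-\|V\|_\infty$. Over $[\lambda_\infty,0]$ we obtain $\Mas(\mu(\lambda);\beta_Y)=-\Mor(L^Y)$. The pairs $(\mu(\lambda),\beta(t))$ have total index zero around the boundary of $[\lambda_\infty,0]\times[0,1]$, which is the first equality. The second follows from (i).
\end{proof}

\section{The correction term $\kappa$}\label{secKappa}

In this section we absorb $\lambda_k$ into $V$, so that $L^G\phi=0$. Let $D_j$ be the nodal domains and $u_j=|\phi|1_{D_j}$.

\begin{proof}[Proof of Corollary \ref{nodal}]
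The functions $(u_j-\epsilon)_+$ lie in $\cH$, vanish near $\Sigma$, and converge in $H^1$. Hence $u_j\in\cH_0$. If $v\in\cH$ vanishes near $\Sigma$, then $Q(u_j,v)=\pm Q(\phi,v1_{D_j})=0$, so $u_j\in\ker L^D$. If $v$ is also bounded, testing the equation for $\phi$ with $v^2/\phi$ gives
\[
Q(v,v)=\int_{M\setminus\Sigma}\phi^2|\nabla(v/\phi)|^2 .
\]
By Fatou's lemma the inequality $\ge$ holds for all $v\in\cH_0$. Thus $\Mor(L^D)=0$, and the $u_j$ form a basis of $\ker L^D$. Now apply Theorem \ref{main}(i) with $\Mor(L^G)=k-1$.
\end{proof}

Testing with $v\min(u_j/\epsilon,1)$ for $v\ge0$ shows that $u_j$ is a subsolution. So there are nonnegative Radon measures $\eta_j$ on the interior of $M$, supported in $\{u_j=0\}$, such that $Q(u_j,v)=-\int v\,d\eta_j$ for test functions $v$. If $n(\phi)\ge2$, Harnack's inequality shows that no $\eta_j$ vanishes. Put $\eta=\sum\eta_j$ and $f_j=d\eta_j/d\eta$.

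The next lemma is a variable coefficient form of Tsirelson's theorem on triple points \cite{T}. The use of blow-ups follows Tolsa and Volberg \cite{TV}; compare also \cite{AM}. A bound of the first kind, for subsolutions sharing a Riesz measure, goes back to Eremenko and Lewis \cite{EL}.

\begin{lemma}\label{triple}
Let $d\ge3$. At $\eta$-almost every point, at most $C(d,K)$ of the $f_j$ are nonzero. If $g$ is continuous, at most two are.
\end{lemma}

\begin{proof}
We work in finitely many charts in which $g_0$ is within a factor $2$ of the Euclidean metric. Almost every point is a Lebesgue point of all the $f_j$ with respect to $\eta$, and satisfies $\eta(B_s)\ge cs^d$ for small $s$. Take such a point as the origin, and consider only the indices with $f_j(0)>0$. For these $u_j(0)=0$.

Divide the $u_j$ by a positive local solution $h$ of $Lh=0$ with $h(0)=1$. This multiplies the measures by $h$ and the coefficient matrix by $h^2$. So we may assume that $\dv(A\nabla u_j)=\eta_j$ near $0$, where the ellipticity of $A$ is controlled by $d$ and $K$, and $A$ is continuous if $g$ is. Set
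\[
v_j=u_j/f_j(0),\qquad I(s)=\int_{B_s}|y|^{2-d}\,d\eta(y).
\]
For small $s$ we have $\frac12\eta(B_s)\le\eta_j(B_s)/f_j(0)\le2\eta(B_s)$. By the layer cake formula the same comparison holds for the integrals of $|y|^{2-d}$.

Let $H_{j,s}\ge v_j$ solve $\dv(A\nabla H_{j,s})=0$ in $B_s$ with the boundary values of $v_j$. Since $v_j(0)=0$, the Riesz decomposition gives
\[
H_{j,s}(0)=\frac1{f_j(0)}\int_{B_s} G_s(0,y)\,d\eta_j(y),
\]
where $G_s$ is the Green function of $B_s$. By \cite{LSW}, $G_s(0,y)\le C|y|^{2-d}$ on $B_s$ and $G_s(0,y)\ge c|y|^{2-d}$ on $B_{s/2}$. Harnack's inequality and the maximum principle now give
\begin{equation}\label{twosided}
c\sup_{B_{s/2}}v_j\le I(s)\le C\sup_{B_{2s}}v_j,
\end{equation}
with constants depending only on $d$ and $K$.

Because $I(s)\ge s^{2-d}\eta(B_s)$ decays no faster than $s^2$, there are $s_l\to0$ with $I(16s_l)\le300\,I(s_l)$. By \eqref{twosided}, the subsolutions $v_j^l(x)=v_j(s_lx)/I(s_l)$ are at most $C$ on $B_8$ and have supremum at least $c$ on $B_2$. The local maximum estimate gives $\|v_j^l\|_{L^2(B_4)}\ge c$. The disjoint sets $\{v^l_j>0\}\cap B_4$ thus each have volume at least $c(d,K)$, which proves the first claim.

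Suppose that $A$ is continuous and that the indices $1,2,3$ all occur. By Caccioppoli's inequality a subsequence of $v_j^l$ converges, weakly in $H^1(B_4)$ and strongly in $L^2(B_4)$. The limits $\bar v_j$ are nonzero, and their pairwise products vanish. By the Lebesgue point property, the Riesz measure of $v_1^l-v_2^l$ has total variation $o(I(4s_l)/I(s_l))=o(1)$ on $B_4$. Hence $\bar v_1-\bar v_2$ solves an equation with constant coefficients and is real analytic. It vanishes on $\{\bar v_3>0\}$, which has positive measure. So $\bar v_1=\bar v_2$, and both are zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume $n=n(\phi)\ge2$. Let $p$ be the bound in Lemma \ref{triple}. If $\sum c_ju_j\in\ker L^G$, then $\sum c_jf_j=0$ almost everywhere. After discarding a null set, the vectors $f(x)=(f_1(x),\dots,f_n(x))$ therefore span a space of dimension at most $n-\kappa$, and each has at most $p$ nonzero entries. Choose a basis among them. Since no $\eta_j$ vanishes, each coordinate is nonzero on some basis vector. Hence $n\le p(n-\kappa)$, and $n-\kappa\le k-1$ by Corollary \ref{nodal}.
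\end{proof}

\section{Applications to Courant's theorem}\label{secApp}

We now prove Theorems \ref{holder} and \ref{wada}. In each case we construct a Schr\"odinger operator for which $\kappa$ is large and $\Mor_0(\Lambda)=0$.

\subsection{Removing the potential}
In coordinates, a form $\int (A\nabla v\cdot\nabla v+Wv^2)\,dx$, with $A$ symmetric and uniformly elliptic and $W$ bounded, is the form of $-\Delta_g+V$ for
\begin{equation}\label{metric}
g=(\det A)^{1/(d-2)}A^{-1},\qquad V=W/\sqrt{\det g}.
\end{equation}
The potential can then be removed by the conformal change familiar from the negative case of the Yamabe problem \cite{KW}.

\begin{lemma}\label{conformal}
Let $d\ge3$ and $\Mor(L^G)\ge1$. There is a positive continuous function $f$ on $M$ such that, for $\tilde g=f^{4/(d-2)}g$ and the same boundary conditions, $-\Delta_{\tilde g}-1$ has Morse index $\Mor(L^G)$ and kernel $f^{-1}\ker L^G$. If $g$ is H\"older continuous and $\p M$ is smooth, then $f$ is Lipschitz.
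\end{lemma}

\begin{proof}
Let $p=(d+2)/(d-2)$. The lowest eigenvalue of $Q$ on $H^1(M)$ is negative, and its eigenfunction $\psi$ is continuous and strictly positive. A small multiple of $\psi$ is a subsolution of the Neumann problem $Lf=-f^p$, and a large constant is a supersolution. Monotone iteration yields a solution $f$ between them. Elliptic regularity makes $f$ continuous, and $C^{1,\alpha}$ under the additional hypotheses. For bounded $v\in H^1(M)$,
\[
Q(fv,fv)=\int f^2|\nabla v|^2+Q(f,fv^2)=\int\big(|\nabla v|_{\tilde g}^2-v^2\big)\,d\mathrm{vol}_{\tilde g}.
\]
This identity shows that the $H^1$ norms of $fv$ and $v$ are comparable. So multiplication by $f$ extends to an automorphism of $H^1(M)$. It preserves the Dirichlet conditions and intertwines the two forms.
\end{proof}

It therefore suffices to produce $L^G$ with Morse index $k-1$, the required nullity, and a null function with the required nodal count.

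\subsection{Continuous metrics}
We first build a solution on $\bbR\times\bbT^{d-1}$ that vanishes for large $t$. Here $\bbT=\bbR/2\pi\mathbb Z$, and the coordinates are $(t,x,y,z)$ with $z\in\bbT^{d-3}$. The scheme of alternating Fourier modes and absorbing the cutoff errors into the coefficients is due to Pli\'s, Miller and Mandache \cite{P,Mi,Ma}, and compactly supported eigenfunctions were first found by Filonov \cite{Fi}. We give the details because we need a solution that starts from the lowest mode, in order to control the Morse index.

Rescaling $\varpi$ and replacing it by $\min(\varpi(s),\sqrt s)$, we may assume that $\varpi(1)=1$ and $\varpi(s)\le\sqrt s$.

\begin{lemma}\label{plis}
There are $T>0$, a symmetric uniformly elliptic matrix $A$ with modulus of continuity $C\varpi$, and a smooth weak solution of $\dv(A\nabla u)=0$ on $\{t\ge0\}$, with the following properties. For $t\ge T$ we have $u=0$ and $A=I$. For $t$ near $0$ we have $u=F(t)\cos x$ with $F>0$, and $A=\diag(1,a^x(t),a^y(t),I)$ is smooth.
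\end{lemma}

\begin{proof}
The hypothesis on $\varpi$ implies that the decreasing function $\tau_0(s)=\varpi^{-1}(1/s)$ is integrable on $[1,\infty)$. For $\sigma\ge2$ put
\[
\tau(\sigma)=\int_1^\infty\tau_0(s)\frac{s\sigma^2}{(s+\sigma)^4}\,ds .
\]
Then $\tau$ is integrable, and $|\sigma^l\tau^{(l)}|\le C_l\tau$. Restricting the integral to $[1,2]$ and to $[\sigma/2,\sigma]$, and using concavity, gives
\begin{equation}\label{tau}
\tau(\sigma)\ge c\sigma^{-2},\qquad \varpi(\tau(\sigma))\ge c/\sigma .
\end{equation}
Fix a large even integer $m_0$. Define $\sigma(t)$ by $dt=\tau(\sigma)\,d\sigma$ and $\sigma(0)=m_0$. Then $\sigma\to\infty$ as $t$ increases to a finite time $T$. With primes denoting $t$-derivatives, set
\[
\Phi(t)=\int_0^t\sigma^5,\qquad F_m=e^{-\Phi-m(\sigma-m)^2},\qquad a_m=\frac{F_m''}{k_m^2F_m},
\]
where $k_m=m^5$, except that $k_{m_0}=1$. We have $-F_m'/F_m=\sigma^5+2m(\sigma-m)/\tau$. By \eqref{tau}, on $|\sigma-m|\le2$ it follows that $a_{m_0}\ge1$, and that $|a_m-1|+|\p_\sigma a_m|\le C/m$ for $m\ne m_0$.

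Choose a cutoff $\chi$ equal to $1$ on $[-0.7,0.7]$ and supported in $(-0.9,0.9)$. Choose $\chi_1\ge0$ equal to $1$ on $[-0.9,0.9]$ and supported in $(-1.1,1.1)$, whose translates by even integers sum to $1$. Let $x_m=x$ for even $m$ and $x_m=y$ for odd $m$. With $f_m=\chi(\sigma-m)F_m$, define
\[
u=\sum_{m\ge m_0}f_m\cos(k_mx_m),\qquad a^x=\sum_{m\text{ even}}\chi_1(\sigma-m)a_m,\qquad a^y=\sum_{m\text{ odd}}\chi_1(\sigma-m)a_m .
\]
For $A_0=\diag(1,a^x,a^y,I)$ we get $\dv(A_0\nabla u)=\sum E_m(t)\cos(k_mx_m)$. The error $E_m=f_m''-k_m^2a_mf_m$ is supported where $0.7\le|\sigma-m|\le0.9$, and these zones are disjoint.

In each component of the $m$th zone exactly one other mode $\hat m=m\pm1$ is present. There $F_m/F_{\hat m}\le e^{-m/3}$ and
\[
u=F_{\hat m}(\cos\zeta+s\cos\xi),\qquad \xi=k_mx_m,\quad\zeta=k_{\hat m}x_{\hat m},\quad s=f_m/F_{\hat m}.
\]
In the variables $(\xi,\zeta)$, direct differentiation gives
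\[
\dv\big(H\nabla(\cos\zeta+s\cos\xi)\big)=-\cos\xi,\qquad
H=\begin{pmatrix}0&2\sin\xi\sin\zeta\\2\sin\xi\sin\zeta&\cos\xi\cos\zeta-2s\sin^2\xi\end{pmatrix}.
\]
So the error is cancelled by adding $(E_m/F_{\hat m})DHD$ to the $(x_m,x_{\hat m})$ block of $A_0$, where $D=\diag(k_m^{-1},k_{\hat m}^{-1})$. This correction and its first derivatives are $O(m^Ce^{-m/3})$. For large $m_0$ the corrected matrix $A$ is therefore uniformly elliptic, and
\[
|A-I|+|\p_\sigma A|+|\nabla_{x,y}A|\le C/\sigma .
\]

Extend by $A=I$ and $u=0$ for $t\ge T$. Since $\Phi\ge c(\sigma^4-m_0^4)$, the function $u$ is smooth, and the equation holds weakly across $t=T$. Finally, compare $A$ at times $t<T$ and $t+\delta$, and write $\sigma=\sigma(t)$, $\tau=\tau(\sigma)$. If $\delta\ge\tau$, the difference is at most $C/\sigma\le C\varpi(\delta)$ by \eqref{tau}. If $\delta<\tau$, it is at most $C\delta/(\sigma\tau)\le C\delta\varpi(\tau)/\tau\le C\varpi(\delta)$ by concavity.
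\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Extend $A$ and $u$ evenly in $t$. For small $\delta$, smooth out $F(|t|)$ on $|t|\le\delta/2$ to a function $f\ge c$ with $|f''|\le C/\delta$. The modified $u$ solves $-\dv(A\nabla u)+W_0(t)u=0$. Here $W_0=f''/f-a^x$ on $|t|\le\delta/2$, and $W_0=0$ elsewhere. Thus $|W_0|\le C_0/\delta$, with $C_0$ independent of $\delta$.

On $\bbT^{d-1}$ consider
\[
S=-\p_x(1+\cos^2x)\p_x+1-3\cos^2x-C_1\Delta_{y,z}.
\]
One checks that $S\cos x=0$ and $S\sin x=2\sin x$. These functions have two zeros each, so by Sturm's oscillation theory they are the second and third eigenfunctions of the periodic problem in $x$. For large $C_1$, all but two eigenvalues of $S$ are therefore at least $2$.

Add $C_0\delta^{-1}\chi_0(t/\delta)S$ to the operator, where $0\le\chi_0\le1$ is smooth, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The function $u$ is still a solution. On the slab $|t|<\delta$ the new form is at least
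\[
\int_{-\delta}^\delta\Big(\|\p_tv\|^2+C_0\delta^{-1}\chi_0\,\langle Sv,v\rangle+W_0\|v\|^2\Big)\,dt ,
\]
with norms taken in $L^2(\bbT^{d-1})$. Split $v=v_1+v_2$, where $v_1(t)$ is the projection onto the two lowest eigenfunctions of $S$. The expression splits accordingly. The contribution of $v_2$ is at least $\int(\|\p_tv_2\|^2+C_0\delta^{-1}\chi_0\|v_2\|^2)\,dt$. If $\int v_1\,dt=0$, the contribution of $v_1$ is at least $(c\delta^{-2}-C\delta^{-1})\int\|v_1\|^2\,dt$. For small $\delta$, the form on the slab is thus positive definite on a subspace of codimension two.

The torus $\bbT^{d-1}$ embeds as a hypersurface in $\bbR^d$. So we can place $k-1$ disjoint copies of $[-2T,2T]\times\bbT^{d-1}$ in the interior of $M$. Define $g$ and $V$ on them by \eqref{metric}. Extend $g$ smoothly, and $V$ by zero. Since $V=0$ outside the slabs, $\Mor_0(L^G)\le2(k-1)$.

The $k-1$ copies of $u$ lie in $\ker L^G$, so $\Mor(L^G)\le k-1$. Each of them changes sign, so their sum $\phi$ has at least $2(k-1)$ nodal domains. Corollary \ref{nodal} gives $n(\phi)\le\Mor_0(L^G)$, hence $n(\phi)=2(k-1)$. Theorem \ref{upper} then gives $\Mor(L^G)=k-1$, and Lemma \ref{conformal} completes the proof.
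\end{proof}

\subsection{Lakes of Wada}\label{secLakes}
For Theorem \ref{wada} we need many disjoint subsolutions that share a Riesz measure. Their domains must then share a boundary, that is, they must be Lakes of Wada. Such lakes with good geometry are constructed, for quasiconformal purposes, in \cite{PW}. We use a direct construction that is adapted to counting flux.

Fix $N\ge2$ and $b=5dN$. A cube of \emph{level} $j$ is a closed cube of the grid $b^{-j}\mathbb Z^d$. Every cube will be labelled as \emph{land} or given a colour in $\{0,1,\dots,N\}$. At level $0$ the cube $P_0=[0,1]^d$ is land, and all others have colour $0$. The children of a coloured cube inherit its colour.

Index the children of a land cube $P$ by $\{0,\dots,b-1\}^d$. For $1\le i\le N$, the \emph{$i$th cross} consists of the children with at least $d-1$ indices equal to $4i$. It is a union of $d$ rows, and has one end cube on each facet of $P$. The children are labelled as follows.
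\begin{itemize}
\item The $i$th cross gets colour $i$. However, an end cube is omitted if the neighbour of $P$ across that facet is coloured with a colour other than $i$.
\item If $e$ end cubes are omitted in all, the children $(2l,b-3,\dots,b-3)$, $1\le l\le e$, get colour $0$. Note that $e\le2dN$.
\item All other children, including the omitted end cubes, are land.
\end{itemize}
Because $d\ge3$, distinct crosses do not touch. The cubes in the second rule touch neither the crosses, nor each other, nor $\p P$. That rule ensures that every land cube has exactly
\[
q=b^d-N(d(b-1)+1)\ge\tfrac45b^d
\]
land children. We put $\theta=b^{d-2}/q<\frac12$.

Identify the $2^d$ cubes around a vertex with $\{0,1\}^d$. Call a subset \emph{monotone} if, after reflecting some coordinates, it is closed under decreasing coordinates. A monotone set and its complement are both connected through facets. In what follows, constants never depend on the level $j$.

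\begin{lemma}\label{cubes}
{\rm(a)} The coloured cubes around any vertex of level $j$ have a single colour and form a monotone set.

{\rm(b)} For every $R$ there is $R'$ such that two land cubes of level $j$ at distance at most $Rb^{-j}$ are joined by a chain of at most $R'$ land cubes of level $j$, with consecutive cubes sharing a facet.
\end{lemma}

\begin{proof}
Part (a) is clear for $j=0$. Assume it at level $j$, and let $v$ be a vertex of level $j+1$. If all the parents containing $v$ are coloured, there is nothing to prove. Otherwise there are three cases.

If $v$ lies on a face of codimension at least two of the level $j$ grid, the cubes around $v$ have the labels of their parents. The pattern is then obtained from a level $j$ pattern by freezing some coordinates. If $v$ is interior to a facet, the coloured set is empty, a pair of adjacent end cubes, or half of the block together with at most one end cube of the same colour. If $v$ is interior to a land cube, the coloured set is empty, one cube, two adjacent cubes, or the centre of a cross with $d$ of its neighbours. All these sets are monotone.

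For (b), note that a $2\times\dots\times2\times1$ block of children of a land cube contains at most $d<2^{d-1}$ coloured cubes. Together with (a), this shows that the land children of a land cube are connected through facets. Moreover, land cubes sharing a facet have land children sharing a facet, for example at the corners. So chains can be refined from one level to the next. Now go up a number of levels depending only on $R$, until the ancestors of the two given cubes touch or coincide. Join the ancestors using (a), and refine.
\end{proof}

Fix a colour $i\ge1$. For $j\ge1$ let $U_j\subset P_0$ be the union of the level $j$ cubes of that colour, so that $U_j\subset U_{j+1}$. We smooth $U_j$ in \emph{level $j$ units}, that is, after dilating by $b^j$. Let $\chi$ be a smooth even probability density, positive on $(-\frac12,\frac12)$ and zero elsewhere. Fix $s_0<1$ with $1-s_0<(\int_{1/4}^{1/2}\chi)^d$, and define
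\[
F_j=1_{U_j}*\chi^{\otimes d},\qquad G_j=\{F_j>s_0\},\qquad S_j=\{F_j=s_0\}.
\]

\begin{lemma}\label{surfaces}
The following hold in level $j$ units.
\begin{enumerate}
\item[(a)] $S_j$ is a smooth closed hypersurface bounding $G_j\subset U_j$, and $G_{j+1}$ contains the $\frac18$-neighbourhood of $G_j$.
\item[(b)] Each of $S_j$, $S_{j+1}$, $G_{j+1}\setminus G_j$ and the land of level $j$ lies within distance $C$ of each of the others.
\item[(c)] For every $R$ there is $R'$ such that points of $S_j$ at distance at most $R$ are joined by a path in $S_j$ of diameter at most $R'$. In particular, $S_1$ and $G_1$ are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_v$ be the unit cube centred at a vertex $v$. On $P_v$, the function $F_j$ is the multilinear interpolant of the pattern at $v$, in the variables $\int_{-1/2}^{x_l-v_l}\chi\in[0,1]$. By Lemma \ref{cubes}(a) it is monotone in each of them. Suppose $0<F_j(x)<1$, and freeze the variables that equal $0$ or $1$ at $x$. The remaining pattern is monotone and nonconstant, so some partial derivative is nonzero at $x$. Thus $s_0$ is a regular value. If $F_j(x)\ge s_0$, the choice of $s_0$ implies that $U_j$ contains the ball of radius $\frac14$ about $x$ in the maximum norm. Then $F_{j+1}=1$ on the ball of radius $\frac18$. This proves (a).

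A point of $\overline{G_{j+1}}\setminus G_j$ lies in a level $j$ cube that is land or has colour $i$, and is close to a cube that does not have colour $i$. By Lemma \ref{cubes}(a) it is close to land. Conversely, every land cube contains a cross of colour $i$, and so does its parent. This proves (b).

The surface $S_j$ meets $P_v$ exactly when $v\in\p U_j$. In that case $\{F_j\ge s_0\}\cap P_v$ and $\{F_j\le s_0\}\cap P_v$ are closed and connected, by monotonicity, and they cover $P_v$. Their intersection $S_j\cap P_v$ is connected because a cube is unicoherent. If the grid edge from $v$ to $v'$ lies in $\p U_j$, then $S_j$ meets $P_v\cap P_{v'}$. So it suffices to prove (c) for the cubical complex $\p U_j$.

For a land cube $P$ of level $j-1$, let $\Gamma_P$ be the union of the facets separating a land child of $P$ from a cube of colour $i$. By Lemma \ref{cubes}(a), $\p U_j=\bigcup\Gamma_P$. The set $\Gamma_P$ consists of the surface of the $i$th cross, together with the facets that $P$ shares with cubes of colour $i$, each pierced by an arm of that cross. Hence it is connected. If land cubes $P$ and $P'$ share a facet, their crosses join, and $\Gamma_P$ meets $\Gamma_{P'}$. Now apply Lemma \ref{cubes}(b).
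\end{proof}

Up to integer translations, only finitely many configurations of $S_j$ and $S_{j+1}$ occur in a ball of given radius, in level $j$ units. Consequently all local geometric constants are uniform in $j$. In particular, for a fixed small $\delta<\frac1{16}$ the exterior collars
\[
C_j=\Psi(S_j\times[0,1]),\qquad\Psi(y,s)=y+s\delta\nu(y),
\]
are uniformly smoothly embedded. Put $S_j'=\Psi(S_j\times\{1\})$ and $\Omega_j=G_{j+1}\setminus(G_j\cup C_j)$. The shell $\Omega_j$ has inner boundary $S_j'$ and outer boundary $S_{j+1}$.

\subsection{Measurable metrics}
Choose a nested sequence of land cubes at random, taking each land child with probability $1/q$. Let $\eta$ be the law of the limit point, and $\eta_P$ the part of $\eta$ that comes from sequences passing through $P$. The support of $\eta$ contains the edges of $P_0$.

Fix a colour and a positive continuous function $\rho$ on $P_0$. We shall construct a subsolution on the lake $D=\bigcup G_j$ whose Riesz measure is $\rho\eta$. We prescribe the function and its flux first, and read off the coefficients afterwards, as David and Mayboroda did in the plane \cite{DM}.

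For a land cube $P$ of level $j$ let $m(P)=q^j\int\rho\,d\eta_P$. These numbers lie between positive constants, and $m(P)$ is the average of $m$ over the land children of $P$. In level $j$ units, let $\psi_P\ge0$ be the translate to the centre of $P$ of a fixed smooth bump function that equals $1$ on $B_{R_0}$. By Lemma \ref{surfaces}(b), we can fix $R_0$ so large that $\sum\psi_P\ge1$ on $\overline{G_{j+1}}\setminus G_j$, and that $B_{R_0}(P)$ meets each of $S_j$ and $S_{j+1}$ in area at least $c$. Define
\[
h_j=\sum_P m(P)\frac{\psi_P}{\int_{S_j}\psi_P}\qquad\text{on }S_j .
\]
Then $c\le h_j\le C$, and $h_j$ has uniformly bounded derivatives. Let $h_j'$ be the density on $S_j'$ of the measure obtained by transporting $h_j$ along the collar.

\begin{lemma}\label{shell}
In level $j$ units, with $\nu$ the outward normal to $\Omega_j$, the problem
\[
\Delta w_j=0\text{ in }\Omega_j,\qquad\p_\nu w_j=h_j'\text{ on }S_j',\qquad w_j=0\text{ on }S_{j+1}
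\]
has a unique solution. It satisfies $0\le w_j\le C$, $|\nabla w_j|\le C$, and $-\p_\nu w_j\ge c$ on $S_{j+1}$.
\end{lemma}

\begin{proof}
Every $x\in\overline{\Omega_j}$ can be joined to both $S_j'$ and $S_{j+1}$ within $\overline{\Omega_j}\cap B_C(x)$. To see this, use Lemma \ref{surfaces}(b) to find a segment near $x$ from $S_j'$ to $S_{j+1}$. It contains a subsegment in $\overline{\Omega_j}$ joining these two surfaces. Join $x$ to a nearest boundary point, and join that point to the subsegment by Lemma \ref{surfaces}(c). In particular the problem is uniquely solvable. The maximum principle and Hopf's lemma give $w_j\ge0$, and $-\p_\nu w_j>0$ on $S_{j+1}$.

Suppose that $\sup w_j$ is unbounded in $j$. Translate by integer vectors so that the maximum is attained in the unit cube. Pass to a subsequence along which $\sup w_j\to\infty$ and the configuration in each fixed ball is eventually constant. By Schauder estimates, a further subsequence of $w_j/\sup w_j$ converges to a harmonic function $w\le1$ on the limit domain. It attains the value $1$, has zero normal derivative on the inner boundary, and vanishes on the outer boundary. The strong maximum principle and Hopf's lemma force $w\equiv1$ on a component. This is impossible, since the component reaches the outer boundary. So the $w_j$ are uniformly bounded, and Schauder estimates bound their derivatives.

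If $\p_\nu w_j(x_j)\to0$ for some points $x_j\in S_{j+1}$, the same procedure without normalization gives a harmonic function $w\ge0$ with zero Cauchy data at a point of the outer boundary. By Hopf's lemma $w$ vanishes on the corresponding component. This contradicts $\p_\nu w\ge c$ on the inner boundary.
\end{proof}

Let $e_{j+1}=qb^{1-d}(-\p_\nu w_j)$, regarded as a density on $S_{j+1}$ in level $j+1$ units. To start the sequence, solve $-\Delta w_0=c_0$ in $G_1$ with $w_0=0$ on $S_1$, in level $1$ units. The constant $c_0>0$ is chosen so that $e_1=-\p_\nu w_0$ has the same integral as $h_1$. Then $c\le e_j\le C$ for all $j\ge1$.

The flux arriving at $S_j$ has density $e_j$, whereas the next shell requires $h_j$. The following lemma says that a bounded tangential flow makes up the difference.

\begin{lemma}\label{shear}
In level $j$ units there is a tangent vector field $T_j$ on $S_j$ with $|T_j|\le C$ and $\dv T_j=e_j-h_j$ weakly.
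\end{lemma}

\begin{proof}
For $j=1$ this holds because $S_1$ is connected. We prove it on $S_{j+1}$, working in level $j$ units. Fix $f\in C^\infty(S_{j+1})$, and write $\approx$ for equality up to an error of at most $C\|\nabla f\|_{L^1(S_{j+1})}$. For each land cube $P$ of level $j$, let $f_P$ be the mean of $f$ over $S_{j+1}\cap B_{R_0}(P)$.

Fix $R\geq R_0$. By Lemma \ref{surfaces}(c), the set $S_{j+1}\cap B_R(P)$ lies in a connected smooth subdomain of $S_{j+1}$ of bounded diameter. These subdomains can be chosen from finitely many shapes. Summing the Poincar\'e inequalities on them gives
\begin{equation}\label{poincare}
\sum_P\int_{S_{j+1}\cap B_R(P)}|f-f_P|\approx0,\qquad\text{and hence}\qquad\sum_{\operatorname{dist}(P,\hat P)\le R}|f_P-f_{\hat P}|\approx0 .
\end{equation}
Put $\tilde f=\sum f_P\psi_P/\sum\psi_P$. Near $P$, both $|\tilde f-f_P|$ and $|\nabla\tilde f|$ are bounded by $C\sum|f_P-f_{\hat P}|$, summed over nearby $\hat P$. So $\int_{S_{j+1}}|f-\tilde f|\approx0$ and $\int_{\Omega_j}|\nabla\tilde f|\approx0$. Green's formula and Lemma \ref{shell} now give
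\[
\int_{S_{j+1}}(-\p_\nu w_j)f\approx\int_{S_{j+1}}(-\p_\nu w_j)\tilde f\approx\int_{S_j'}h_j'\tilde f\approx\sum_Pm(P)f_P=\frac1q\sum_P\sum_{P'\subset P}m(P')f_P,
\]
where $P'$ runs over the land children of $P$. By \eqref{poincare}, the last sum is $\approx q^{-1}\int h_{j+1}f$, with area measured in level $j+1$ units. In those units we have therefore shown that
\[
\Big|\int_{S_{j+1}}(e_{j+1}-h_{j+1})f\Big|\le C\|\nabla f\|_{L^1(S_{j+1})}.
\]
The Hahn--Banach theorem provides $T_{j+1}\in L^\infty$.
\end{proof}

\begin{lemma}\label{lake}
For every sufficiently small $\epsilon_0>0$ there are a symmetric uniformly elliptic matrix $A$ on $D$, a potential $W$, and a continuous function $u\in H^1(\bbR^d)$ that is positive on $D$ and zero elsewhere, such that
\begin{equation}\label{riesz}
\int_D\big(A\nabla u\cdot\nabla v+Wuv\big)=-\int v\rho\,d\eta\qquad\text{for all }v\in C^\infty(\bbR^d).
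\end{equation}
On $G_1$ we have $A=\epsilon_0^{-1}I$ and $|W|\le b^2c_0$. Outside $G_1$ we have $W=0$.
\end{lemma}

\begin{proof}
We define a function $\hat u$ and a flux $J$ in level $j$ units, find $A$ with $A\nabla\hat u=-J$, and set $u(x)=\theta^j\hat u(b^jx)$. Since $\theta b^{2-d}=q^{-1}$, a flux through a surface is multiplied by $q^{-j}$ when we return to the original units. Let $\epsilon>0$ be small and independent of $j$.

On $G_1$ put $\hat u=1+\epsilon_0w_0$, $J=-\nabla w_0$ and $A=\epsilon_0^{-1}I$. The equation $-\dv(A\nabla u)+Wu=0$ holds there with $W=-b^2c_0/\hat u$.

On $\Omega_j$ put $\hat u=\theta+\epsilon w_j$, $J=-\nabla w_j$ and $A=\epsilon^{-1}I$.

On $C_j$ we use the coordinates $(y,s)\in S_j\times[0,1]$ with the product measure. With $\bar w(y)=w_j(\Psi(y,1))$, put
\[
\hat u=1-s\big(1-\theta-\epsilon\bar w(y)\big),\qquad J=\big(T_j(y),\,(1-s)e_j(y)+sh_j(y)\big).
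\]
This field is divergence free by Lemma \ref{shear}. For small $\epsilon$,
\[
-J\cdot\nabla\hat u=\big((1-s)e_j+sh_j\big)(1-\theta-\epsilon\bar w)-\epsilon s\,T_j\cdot\nabla\bar w\ge c .
\]
Push $J$ forward by $\Psi$ as a vector density. Then $p=-\nabla\hat u$ and $J$ are bounded, and $p\cdot J\ge c$. The symmetric matrix
\[
A=\frac{J\otimes J}{p\cdot J}+I-\frac{p\otimes p}{|p|^2}
\]
satisfies $Ap=J$. It is positive definite, and uniformly so because $(p,J)$ ranges over a compact set.

The function $u$ is continuous across $S_j$ and $S_j'$. So is the normal flux, by the definitions of $e_j$ and $h_j'$. On $C_j\cup\Omega_j$ we have $\theta^{j+1}\le u\le\theta^j$ and $|\nabla u|\le C\theta^jb^j$. This set has volume at most $Cq^jb^{-jd}$, so it contributes at most $C\theta^j$ to the Dirichlet integral. Extend $u$ by zero. The Lipschitz functions $(u-\theta^j)_+$ converge to $u$ uniformly and in $H^1(\bbR^d)$.

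Finally, integrate by parts over $G_j\cup C_j$. The integral in \eqref{riesz} over this set equals $-\int v\,d\eta^{(j)}$, where $\eta^{(j)}$ is the flux measure on $S_j'$. By construction $\eta^{(j)}$ is a sum over the land cubes $P$ of level $j$. The summand for $P$ is a positive measure of mass $q^{-j}m(P)=\int\rho\,d\eta_P$, supported within $Cb^{-j}$ of $P$. Hence $\eta^{(j)}\to\rho\eta$ weakly, which proves \eqref{riesz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wada}]
Take $N=k+r-1$, and identify $P_0$ with a cube in a chart in the interior of $M$. The lakes $D_1,\dots,D_N$ are disjoint open sets. Apply Lemma \ref{lake} in $D_i$ with
\[
\rho_i(x)=(1+ix_1)^{k-2},
\]
and call the resulting function $u_i$. Define $g$ and $V$ by \eqref{metric} on the lakes, and put $g=g_0$, $V=0$ elsewhere.

Choose $\epsilon_0$ small. By the Poincar\'e inequality on the $N$ connected sets $G_1$, the form $Q$ is positive definite on the functions that have mean zero on each of them. So $\Mor_0(L^G)\le N$.

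By \eqref{riesz}, the function $\sum c_iu_i$ lies in $\ker L^G$ exactly when $\sum c_i\rho_i$ vanishes on the support of $\eta$. As the support contains the edges of $P_0$, this means that $\sum c_i\rho_i$ is the zero polynomial. By Vandermonde's determinant, any $k-1$ of the $\rho_i$ form a basis of the polynomials in $x_1$ of degree at most $k-2$. The relations among the $\rho_i$ therefore form a space of dimension $r$, and a generic relation has all $c_i\ne0$.

For such a relation, $\phi=\sum c_iu_i$ is nonzero exactly on $\bigcup D_i$. Corollary \ref{nodal} gives
\[
N\le n(\phi)=\Mor_0(L^G)-\Mor_0(\Lambda)\le N .
\]
Thus the $D_i$ are the nodal domains, $\Mor_0(L^G)=N$ and $\Mor_0(\Lambda)=0$. It follows that $\dim\ker L^G=\kappa=r$ and $\Mor(L^G)=N-r=k-1$. Lemma \ref{conformal} completes the proof.
\end{proof}

\end{document}
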